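\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\mathbf{P}}
\newcommand{\e}{\mathbf{E}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\bw}{\bar w}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Mean-field critical behaviour of the spread-out Heisenberg and $O(n)$ models above four dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the classical $O(n)$ spin model on $\Z^d$, $d\geq5$, with interactions of large finite range. For one or two components its critical behaviour has been determined with the help of correlation inequalities, which are not available for $n\geq3$. We prove, for every $n$, that the critical exponents take the values $\gamma=1$, $\nu_2=1/2$ and $\eta=0$, and that the critical spin field converges to the Gaussian free field. We also find the sharp asymptotics of the critical point. The required range does not depend on $n$. The main step is an approximate form of the second Griffiths inequality, valid up to the critical point.
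\end{abstract}

AMS 2020 {\em subject classifications}: Primary 82B27, 60K35; Secondary 82B20, 82B41.

\section{Introduction and the main result}

This paper concerns the critical point of the classical $O(n)$ model. The cases $n=1,2,3$ are the Ising, XY and Heisenberg models.

Write $|x|$ for the supremum norm and $\|x\|$ for the Euclidean norm. For an integer $L\geq1$, the range, put
\[
g=(2L+1)^{-d},\qquad J(x)=g\,1(|x|\leq L),\quad x\in\Z^d .
\]
Each site of a finite set $\Lambda\subset\Z^d$ carries a spin $\sigma_x=(\sigma_x^1,\dots,\sigma_x^n)$ on the sphere of radius $\sqrt n$ in $\R^n$. The state $\av{\cdot}_\Lambda$ has density proportional to
\begin{equation}\label{gibbs}
\exp\Big(\frac\beta2\sum_{x,y\in\Lambda}J(x-y)\,\sigma_x\cdot\sigma_y\Big)
\end{equation}
with respect to the product of uniform measures. The critical point is the end of the high temperature phase:
\[
\beta_c=\inf\Big\{\beta\geq0:\ \sup_{\Lambda\ni0}\ \sum_{x\in\Lambda}\av{\sigma^1_0\sigma^1_x}_\Lambda=\infty\Big\}.
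\]
When the states converge as $\Lambda\uparrow\Z^d$, we denote the limit by $\av{\cdot}$ and set
\[
G(x)=\av{\sigma_0^1\sigma_x^1},\qquad \chi=\sum_xG(x),\qquad \xi_2^2=\frac1\chi\sum_x\|x\|^2G(x).
\]
These are the two-point function, the susceptibility and the squared correlation length of order two.

It is a classical prediction that for $d>4$, and for every $n$, the model has the critical behaviour of the Gaussian free field. The first proofs were given for the Ising model.

\begin{Theorem}[Aizenman \cite{Aiz}, Fr\"ohlich \cite{Fro}]
For the nearest-neighbour model with $n=1$ and $d\geq5$, the susceptibility is bounded above and below by multiples of $(\beta_c-\beta)^{-1}$, and the scaling limits are Gaussian.
\end{Theorem}

Fr\"ohlich's argument also treats two components. The asymptotics of the critical two-point function came later, from the lace expansion.

\begin{Theorem}[Sakai \cite{Sak1,Sak2}]
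Let $n=1$ and $d\geq5$, and let $L$ be large. Then at $\beta_c$ we have $G(x)\sim A\|x\|^{2-d}$ as $x\to\infty$, for some $A>0$.
\end{Theorem}

Brydges, Helmuth and Holmes \cite{BHH} obtained the same asymptotics for the weakly coupled $|\varphi|^4$ model with one or two components. The recent general method of Duminil-Copin, Markar, Panis and Slade \cite{DMPS} covers the Ising and XY models, and again $|\varphi|^4$ with one or two components.

All of these results stop at $n=2$. The proofs need to know that weakening the couplings in part of the lattice does not increase the two-point function. This follows from the second Griffiths inequality, which Ginibre \cite{Gin} extended to $n=2$ and which, as far as we know, is open for $n\geq3$. For general $n$ there are renormalisation group results for the $|\varphi|^4$ model with a small quartic term (see \cite{BBS,ST}). For spins of fixed length, the $1/n$ expansion \cite{Kup} applies at fixed temperatures above the critical temperature of the spherical model. We know of no earlier determination of the critical exponents of a finite-range Heisenberg model on $\Z^d$.

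Our purpose is to remove the restriction on $n$. Let $(X_t)_{t\geq0}$ be the discrete time random walk with step distribution $J$, and let $C(x)=\sum_{t\geq0}\p_0[X_t=x]$ be its Green's function.

\begin{Theorem}\label{main}
Let $d\geq5$. There is $L_0=L_0(d)$ such that the following holds for all $L\geq L_0$ and all $n\geq1$, with implied constants depending only on $d$. The states $\av{\cdot}_\Lambda$ converge for every $\beta\leq\beta_c$, and:
\begin{description}
\item[a.] $\beta_c=C(0)+O(g^2/n)$.
\item[b.] For $\beta<\beta_c$ the function $G$ decays exponentially, and
\[
\chi=\frac{1+O(g)}{\beta_c-\beta}.
\]
If also $\beta\geq1/2$, then $\xi_2\asymp L(\beta_c-\beta)^{-1/2}$.
\item[c.] At $\beta_c$, uniformly in $x\in\Z^d$,
\[
G(x)=\big(1+O(g^2/n)\big)\frac{C(x)}{C(0)}.
\]
Moreover $G(x)\sim A\|x\|^{2-d}$ as $x\to\infty$, for some $A=A(d,n,L)>0$.
\item[d.] At $\beta_c$ the random variables
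\[
N^{-(d+2)/2}\sum_xf(x/N)\,\sigma_x^i,\qquad f\in C_c(\R^d),\quad 1\leq i\leq n,
\]
converge as $N\to\infty$, in finite-dimensional distributions and in moments, to $n$ independent Gaussian free fields with covariance kernel $A\|x-y\|^{2-d}$.
\end{description}
\end{Theorem}

Part a can be made explicit by an elementary computation.

\begin{Lemma}\label{theta}
Let $U_1,U_2,\dots$ be independent and uniform on $[-1,1]^d$. As $L\to\infty$,
\[
\frac{C(0)-1}{g}\to\vartheta=\sum_{t\geq0}\p\big[U_1+\dots+U_t\in[-1,1]^d\big].
\]
\end{Lemma}

\begin{Remark}
Thus $\beta_c-1\sim\vartheta(2L)^{-d}$, uniformly in $n$. For nearest-neighbour couplings the Green's function at the origin is the upper bound on $\beta_c$ of Fr\"ohlich, Simon and Spencer \cite{FSS}. We do not use reflection positivity. We make no claim about $\beta>\beta_c$, or about the nearest-neighbour model.
\end{Remark}

\begin{proof}[Proof of Lemma \ref{theta}]
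We have $\p_0[X_{t+1}=0]=g\,\p_0[|X_t|\leq L]$. The last probability converges to the $t$-th term of $\vartheta$, and it is $O(t^{-d/2})$ uniformly in $L$ by (\ref{heat}) below.
\end{proof}

We now describe the proof. It has a parallel in the work of Berezin and Mytnik \cite{BM} on the contact process with rapid stirring. There the critical value exceeds its mean-field value by a Green's function, which counts collisions between close relatives. Other particles can prevent such collisions, and this error has the unfavourable sign. Berezin and Mytnik observe that a prevented collision comes with a loss of mass in the same short time window. After a change in the order of integration, the error is at most a small multiple of the total loss, and the total loss is controlled by the first moment equation.

The $O(n)$ model has a similar structure. Its two-point function is a sum over walks, and each step of a walk is penalised by the loops through the current site. Weakening some of the spins kills walks. It also destroys loops, which helps the surviving walks, and this is why monotonicity is unclear. However, if the weakened spins destroy a loop of diameter $rL$ through the position of the walk, then they have a comparable chance of killing the walk itself in a time window of length $r^2$. Such loops have total weight of order $gr^{2-d}$. The gain is therefore at most of order $g\sum_rr^{4-d}$ times the loss, the sum being over dyadic $r$. This is small when $d>4$. The precise statement is Lemma \ref{window}. It leads to Proposition \ref{crucial}, our substitute for the Griffiths inequality.

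The other tools are adapted from earlier work. The walk representation is that of Brydges, Fr\"ohlich and Spencer \cite{BFS}, with site weights as in \cite{LT}. The lace expansion is due to Brydges and Spencer \cite{BS}, and it was applied to this representation in \cite{BHH}. The treatment of the resulting convolution equation follows ideas of \cite{HHS,BHK}. Part d uses a tree diagram bound in the manner of \cite{Aiz,Fro}. Formulas like part a were proved for other spread-out models in \cite{HS}.

Section \ref{sec:2} sets up the walk representation and collects estimates on $C$. Section \ref{sec:3} contains the proof of Theorem \ref{main}.

\section{Formal definitions}\label{sec:2}

Throughout, $d\geq5$ and $L$ is large in terms of $d$. The constants $c$, $K$, and those implied by $\lesssim$, $\asymp$ and $O(\cdot)$, depend only on $d$. Functions of a displacement, such as $J$ and $C$, are identified with matrices by $C(x,y)=C(x-y)$. We write $I$ for the identity matrix and $\delta$ for the corresponding function.

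\subsection*{Weakened spins and walks}

For an integer $m\geq0$, let $\mu_m$ be the law of the first $n$ coordinates of a uniform point on the sphere of radius $\sqrt n$ in $\R^{n+2m}$. Let $\mu_\infty$ be the point mass at $0$.

A \emph{field} is a map $k:\Z^d\to\{0,1,\dots,\infty\}$. It \emph{lives in} a finite set $\Lambda$ if $k=\infty$ outside $\Lambda$. For such a field, let $Z_k$ be the integral of (\ref{gibbs}) against $\prod_x\mu_{k_x}(d\sigma_x)$, and let $\av{\cdot}_k$ be the associated state. The choice $k=0$ on $\Lambda$ gives $\av{\cdot}_\Lambda$. Put
\[
G_k(x,y)=\av{\sigma^1_x\sigma^1_y}_k,\qquad b_k(x)=\frac n{n+2k_x},\qquad a_k(x)=b_k(x)\frac{Z_{k+1_x}}{Z_k}.
\]
The matrix $G_k$ is symmetric. Expanding the exponential shows that its entries are nonnegative.

A \emph{walk} is a sequence of sites $\omega=(\omega_0,\dots,\omega_t)$, with length $|\omega|=t\geq0$ and endpoint $\omega^+=\omega_t$. When it is added to a field, $\omega$ stands for $\sum_{i\leq t}1_{\omega_i}$, and $\omega^\circ$ stands for $\sum_{i<t}1_{\omega_i}$. Define
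\begin{align*}
\bw_k(\omega)&=\prod_{i<t}a_{k+1_{\omega_0}+\dots+1_{\omega_{i-1}}}(\omega_i)\,\beta J(\omega_{i+1}-\omega_i),\\
w_k(\omega)&=\bw_k(\omega)\,a_{k+\omega^\circ}(\omega^+).
\end{align*}
If $\omega$ is cut at some time into $\omega'$ and $\omega''$, then
\begin{equation}\label{cut}
\bw_k(\omega)=\bw_k(\omega')\,\bw_{k+(\omega')^\circ}(\omega'').
\end{equation}
The ratios of partition functions telescope. Hence $w_k(\omega)w_{k+\omega}(\eta)$ is unchanged if the two walks are interchanged, or if either is reversed.

\begin{Lemma}\label{rep}
Let $k$ live in a finite set and let $f$ be a polynomial in the spins. Then
\begin{equation}\label{ibp}
\av{\sigma_x^if}_k=\sum_{\omega:\,\omega_0=x}w_k(\omega)\,\av{\partial f/\partial\sigma^i_{\omega^+}}_{k+\omega}.
\end{equation}
Moreover,
\begin{equation}\label{self}
a_k(x)=\frac1{1+2k_x/n+\ell_k(x)},\qquad\text{where}\quad \ell_k(x)=\beta\,(JG_{k+1_x})(x,x).
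\end{equation}
\end{Lemma}

\begin{proof}
We may assume $k_x<\infty$. With $N=n+2m$,
\[
\int e^{v\cdot\sigma}d\mu_m=\sum_{r\geq0}\frac{(n\|v\|^2/2)^r}{r!\,N(N+2)\cdots(N+2r-2)}.
\]
Differentiation in $v_i$ gives $\int\sigma^i\phi\,d\mu_m=\frac nN\int\partial_i\phi\,d\mu_{m+1}$ for exponentials $\phi$, and hence for polynomials and entire functions. Therefore
\begin{equation}\label{onestep}
\av{\sigma^i_xf}_k=a_k(x)\Big\langle\frac{\partial f}{\partial\sigma_x^i}+\beta\sum_uJ(x-u)\sigma^i_uf\Big\rangle_{k+1_x}.
\end{equation}
In particular $G_k(x,x)=a_k(x)(1+\ell_k(x))$.

The same integration by parts in each of the $2m$ hidden coordinates gives
\[
\int(n-\|\sigma\|^2)\phi\,d\mu_m=2m\frac nN\int\phi\,d\mu_{m+1}.
\]
By rotation invariance this yields $n-nG_k(x,x)=2k_xa_k(x)$, and (\ref{self}) follows.

Thus $a_k\leq b_k\leq1$. Now iterate (\ref{onestep}). A walk of length $t$ in $\Lambda$ visits some site at least $t/|\Lambda|$ times, so the product of its factors $b$ decays faster than any exponential in $t$. The remainder therefore tends to zero, and we obtain (\ref{ibp}).
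\end{proof}

By the lemma,
\[
G_k(x,y)=\sum_{\omega:x\to y}w_k(\omega)\ \leq\ F_k(x,y):=\sum_{\omega:x\to y}\bw_k(\omega),\qquad F_k=I+\beta G_kJ.
\]
Changing the factors $a$ along a walk one at a time gives, for two fields $k$ and $k'$,
\begin{equation}\label{tele}
(G_{k'}-G_k)(x,y)=\sum_{\omega:\,\omega_0=x}\bw_{k'}(\omega)\,[a_{k'+\omega^\circ}-a_{k+\omega^\circ}](\omega^+)\,F_{k+\omega}(y,\omega^+).
\end{equation}

\subsection*{The free walk}

Set
\[
[x]=1+|x|/L,\qquad s(x)=g[x]^{2-d},\qquad S=\delta+s .
\]
Expressions such as $s^2$ and $sS$ denote pointwise products.

\begin{Lemma}\label{rw}
We have $JC=C-\delta\asymp s$, and so $C\asymp S$. There is an integer $K_1=K_1(d)$ such that
\begin{equation}\label{early}
\sum_{t\leq K_1r^2}\p_0[X_t=x]\gtrsim C(x)\qquad\text{for } r\geq1,\ |x|\leq rL.
\end{equation}
For $|x|\geq5L$ and $m\leq3$, the lattice differences of $C$ of order $m$ at $x$ are $O((L[x])^{-m}s(x))$.
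\end{Lemma}

\begin{proof}
The coordinates of $X$ are independent. Let $p_t$ be the law of one coordinate at time $t$. Tilt the step distribution by $e^{\eta x}$, where $|\eta|\leq1/L$. The normalising constant is at most $e^{L^2\eta^2/2}$. The tilted weights are monotone and of order $1/L$, so their characteristic function has modulus at most $(1+cL^2\xi^2)^{-1/2}$ for $|\xi|\leq\pi$. Fourier inversion with $\eta=\pm1/(L\sqrt t)$ gives
\begin{equation}\label{heat}
|\nabla^mp_t(x)|\lesssim(L\sqrt t)^{-1-m}e^{-|x|/(L\sqrt t)},\qquad t\geq5,\ m\leq3.
\end{equation}
For $1\leq t\leq4$, the law $p_t$ is bounded by $1/L$ and supported in $[-4L,4L]$. Summation over $t$ gives all the upper bounds.

The law $p_t$ is symmetric and unimodal. By the Paley--Zygmund and Chebyshev inequalities, it gives mass at least $c$ to $\{cL\sqrt t\leq|x|\leq KL\sqrt t\}$. Hence $p_t(x)\gtrsim(L\sqrt t)^{-1}$ for $|x|\leq cL\sqrt t$. Summation over $K_1[x]^2/8\leq t\leq K_1[x]^2/4$ gives the lower bounds.
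\end{proof}

We also use the classical fact that, for fixed $L$, $C(x)$ is asymptotic to a positive multiple of $\|x\|^{2-d}$ (see \cite[Section 4.3]{LL}).

Since $2(d-2)>d$, splitting each convolution at distance $|x|/2$ gives
\begin{equation}\label{conv}
\sum_xs(x)^2\lesssim g,\qquad s^2*s^2\lesssim gs^2,\qquad S*s\lesssim g,\qquad S^2*S\lesssim S .
\end{equation}
Two consequences will be used repeatedly.

\emph{The joining rule.} If $f_1,\dots,f_4\in\{s,S\}$, then by the Cauchy--Schwarz inequality
\[
\sum_u\prod_{i=1}^4f_i(x_i-u)\leq(f_1^2*f_2^2)(x_1-x_2)^{1/2}\,(f_3^2*f_4^2)(x_3-x_4)^{1/2}.
\]
Think of the factors as four lines meeting at $u$. Up to a constant, we may sum over $u$ by joining the lines in pairs of our choice, according to
\begin{equation}\label{join}
(S,S)\mapsto S,\qquad (s,S)\mapsto s,\qquad (s,s)\mapsto\sqrt g\,s .
\end{equation}

\emph{Iteration.} We have $sS\lesssim g\delta+s^2$, so $\sum_x(sS)(x)\lesssim g$ and $(sS)*(sS)\lesssim g\,sS$. Hence, for bounded functions $f,f_0\geq0$,
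\begin{equation}\label{iter}
f\lesssim f_0+(sS)*f\quad\text{implies}\quad f\lesssim S^2*f_0 .
\end{equation}

\section{Proof of Theorem \ref{main}}\label{sec:3}

The proof is a continuity argument for the condition
\begin{equation}\tag{A}
\beta\leq2,\quad\text{and}\quad F_k\leq2C\ \text{ for every field $k$ that lives in a finite set.}
\end{equation}
To compare two fields $k$ and $k'$ we use the following quantities. The suprema are over finitely supported fields $j$ with finite values.
\begin{align*}
\alpha(x)&=\sup_j|a_{k'+j}(x)-a_{k+j}(x)|,\qquad
\lambda(x)=\sup_j|\ell_{k'+j}(x)-\ell_{k+j}(x)|,\\
\Theta(x,y)&=\sup_j\sum_{\omega:x\to y}\big(|w_{k'+j}-w_{k+j}|+|\bw_{k'+j}-\bw_{k+j}|\big)(\omega),\\
q(x)&=\frac{2|k'_x-k_x|}{n+2|k'_x-k_x|}.
\end{align*}
Here $q(x)=0$ if both values are infinite, and $q(x)=1$ if exactly one is. Let $k^\Lambda$ be the field equal to $k$ on $\Lambda$ and to $\infty$ elsewhere.

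The theorem follows from three propositions.

\begin{Proposition}\label{influence}
Assume {\rm (A)}. For every field $k$, the states and the weights of $k^\Lambda$ converge as $\Lambda\uparrow\Z^d$. Each moment converges uniformly in $k$ and in the values of $\beta$ that satisfy {\rm (A)}. The limits satisfy $F_k\leq2C$, (\ref{ibp}), (\ref{self}) and (\ref{tele}). For any two fields,
\begin{equation}\label{infl}
\alpha+\lambda\lesssim S^2*q,\qquad\Theta(x,y)\lesssim\sum_zS(x-z)q(z)S(z-y).
\end{equation}
If {\rm (A)} is assumed only for the fields living in a given $\Lambda$, then (\ref{infl}) holds for those fields.
\end{Proposition}

In particular $G=G_0$ is translation invariant and has the symmetries of $\Z^d$.

\begin{Proposition}\label{lace}
Assume {\rm (A)}. For every field $k$ there is a matrix $P_k$ such that
\begin{equation}\label{laceeq}
G_k=b_kP_k(I+\beta JG_k),\qquad |P_k-I|(x,y)\lesssim(sS^2)(x-y),
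\end{equation}
where $b_k$ acts as a diagonal matrix. The matrix $P_0$ is a convolution with the symmetries of $\Z^d$. With $\theta=\beta\sum_xP_0(x)$, we have
\begin{equation}\label{deconv}
\beta P_0=\theta I+(I-J)\psi,\qquad|\psi(x)|\lesssim\frac{g^2}n\big(\delta(x)+g[x]^{-d-1}\big).
\end{equation}
\end{Proposition}

If $\chi<\infty$, summing (\ref{laceeq}) for $k=0$ gives
\begin{equation}\label{thetachi}
\theta=\frac{\beta\chi}{1+\beta\chi}\in[0,1),\qquad\text{and hence}\qquad\beta\leq1+O(g).
\end{equation}
The third proposition is the central one.

\begin{Proposition}\label{crucial}
Suppose that {\rm (A)} holds and $\chi<\infty$ throughout $[0,\beta]$. Then at $\beta$, for every field $k$ living in a finite set,
\[
F_k(x,y)\leq(1+O(g))\,C(x-y),\qquad\sum_yF_k(x,y)\lesssim\chi .
\]
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Call $\beta$ \emph{admissible} if it satisfies the hypothesis of Proposition \ref{crucial}. The value $0$ is admissible.

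\medskip\noindent\emph{Step 1: exponential decay.}
Let $\beta$ be admissible and put $\bar\chi=\sup_{k,x}\sum_yF_k(x,y)\lesssim\chi$. Cutting a walk into $m+1$ pieces and using (\ref{cut}), we get
\[
\sum_{\omega:\,\omega_0=x}\binom{|\omega|+m}m\bw_k(\omega)\leq\bar\chi^{m+1}.
\]
Multiply by $(2\bar\chi)^{-m}$ and sum over $m$. Since steps have size at most $L$,
\begin{equation}\label{expdecay}
F_k(x,y)\leq2\bar\chi\,\big(1+1/(2\bar\chi)\big)^{-|x-y|/L}.
\end{equation}

\medskip\noindent\emph{Step 2: the derivative in $\beta$.}
Let $k$ live in $\Lambda$. Then $\partial_\beta G_k(x,y)$ is the covariance of $\sigma^1_x\sigma^1_y$ and $\frac12\sum_{u,v}J(u-v)\sigma_u\cdot\sigma_v$. Two applications of (\ref{ibp}), and the symmetry noted after (\ref{cut}), give
\begin{align}\label{deriv}
\partial_\beta G_k(x,y)={}&\sum_{u,v}J(u-v)\sum_{\omega:x\to u}w_k(\omega)\,G_{k+\omega}(v,y)\\
&+\frac n2\sum_{u,v}J(u-v)\sum_{\omega:u\to v}w_k(\omega)\,(G_{k+\omega}-G_k)(x,y).\nonumber
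\end{align}
Assume (A) for the fields living in $\Lambda$. For the pair $k$, $k+\omega$, the value $q(z)$ is at most $2/n$ times the number of visits of $\omega$ to $z$. In the second line of (\ref{deriv}), the total weight of visits to a given $z$ is
\[
\lesssim\sum_{u,v}S(u-z)J(u-v)S(z-v)\lesssim g .
\]
Let $\bar F(x)$ be the supremum of $F_{k'}(u,u\pm x)$ over $u$ and over $k'$ living in $\Lambda$. By (\ref{tele}) and the bound on $\alpha$ in (\ref{infl}),
\begin{equation}\label{dbound}
|\partial_\beta G_k(x,y)|\lesssim(\bar F*J*\bar F+g\bar F*\bar F)(x-y).
\end{equation}

If $\beta$ is admissible, we can instead sum over $y$ in (\ref{tele}) before taking suprema. The second line of (\ref{deriv}) then contributes $O(g\chi^2)$. In the first line, replacing $G_{k+\omega}$ by $G_k$ costs at most a constant times
\[
\sum_zF_k(x,z)\sum_{u,v}S(z-u)J(u-v)(S*S^2)(v-z)\,\chi\lesssim g\chi^2 .
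\]
Therefore
\begin{equation}\label{dchi}
\partial_\beta\sum_yG_k(x,y)=\sum_y(G_kJG_k)(x,y)+O(g\chi^2).
\end{equation}

\medskip\noindent\emph{Step 3: the admissible values are exactly $[0,\beta_c)$.}
Let $\beta$ be admissible. Then $\beta\leq3/2$ and $F_k\leq\frac32C$. Fix $\Lambda$, and regard
\[
Y=\sup_x\,[x]^{d+1}\bar F(x)\geq1
\]
as a function of the inverse temperature. By (\ref{expdecay}), its value at $\beta$ is bounded independently of $\Lambda$.

As long as (A) holds for the fields living in $\Lambda$, (\ref{dbound}) gives
\[
|\partial_\beta F_k(x,y)|\leq K_LY^2[x-y]^{-d-1},
\]
where $K_L$ depends only on $d$ and $L$. So there is $\varepsilon>0$, independent of $\Lambda$, such that within distance $\varepsilon$ of $\beta$ the quantity $Y$ at most doubles and $F_k\leq\frac74C$, as long as (A) holds in $\Lambda$. In the finite set $\Lambda$, the matrices $G_k$ are Lipschitz in $\beta$ uniformly in $k$. Hence (A) cannot fail in this interval. It follows that $\beta+\varepsilon$ is admissible, and that $\chi$ is bounded near $\beta$.

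The admissible values thus form an interval $[0,\beta_*)$. Condition (A) holds at $\beta_*$ by continuity in finite volume, so $\chi(\beta_*)=\infty$. By Proposition \ref{crucial} and Fatou's lemma, $\beta_*=\beta_c$. By Proposition \ref{influence}, the states converge and $G(x)$ is continuous on $[0,\beta_c]$. Fatou's lemma then gives $\chi\to\infty$ as $\beta\uparrow\beta_c$.

\medskip\noindent\emph{Step 4: part b.}
Integrate (\ref{dchi}) with $k=0^\Lambda$ over a compact subinterval of $[0,\beta_c)$, and let $\Lambda\uparrow\Z^d$ using (\ref{expdecay}). This shows that $\chi$ is locally Lipschitz and that $\chi'=(1+O(g))\chi^2$ almost everywhere. Integrating $(1/\chi)'$ up to $\beta_c$ gives the formula for $\chi$.

Write $m_2(f)=\sum_x\|x\|^2f(x)$. By (\ref{laceeq}),
\[
(1-\theta)m_2(G)=(1+\beta\chi)m_2(P_0)+\theta\chi m_2(J).
\]
Here $|m_2(P_0)|\lesssim g^2L^2$ and $m_2(J)\asymp L^2$. Since $\chi\geq G(0)=1$, (\ref{thetachi}) gives $m_2(G)\asymp L^2\chi^2$ for $\beta\geq1/2$.

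\medskip\noindent\emph{Step 5: parts a and c.}
Let $\beta\uparrow\beta_c$ along a sequence on which $\psi$ converges pointwise. It then converges in $\ell^1$, by (\ref{deconv}), and $\theta\to1$. At $\beta_c$, equation (\ref{laceeq}) becomes
\[
(I-J)(I-\psi J)G=\beta_c^{-1}\big(I+(I-J)\psi\big).
\]
So $(I-\psi J)G-\beta_c^{-1}(C+\psi)$ is harmonic for $J$. It tends to zero at infinity, and therefore vanishes.

The function $\phi(x)=\delta(x)+g[x]^{-d-1}$ satisfies $J\lesssim\phi$, $\phi*\phi\lesssim\phi$ and $\phi*C\lesssim C$. Inverting $I-\psi J$ by a Neumann series, we obtain
\[
\beta_cG=C+\zeta*C,\qquad|\zeta|\lesssim(g^2/n)\,\phi .
\]
Hence $\beta_cG(x)=(1+O(g^2/n))C(x)$. Since $G(0)=1$, this proves part a and the first claim of part c.

For fixed $L$, the terms with $|u|>|x|/2$ contribute $O(|x|^{1-d})$ to $\sum_u\zeta(u)C(x-u)$. Dominated convergence for the other terms gives $(\zeta*C)(x)/C(x)\to\sum_u\zeta(u)$. This proves the second claim.

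\medskip\noindent\emph{Step 6: part d.}
Odd moments vanish. By (\ref{ibp}), a moment of order $2m$ is a sum over the pairings that match equal components. Each pairing contributes
\[
\sum w_0(\omega^1)\,w_{\omega^1}(\omega^2)\cdots w_{\omega^1+\dots+\omega^{m-1}}(\omega^m),
\]
where $\omega^i$ joins the $i$-th pair $(x_i,y_i)$. Remove the fields from these weights, beginning with the last, using the bound on $\Theta$ in (\ref{infl}). The sum differs from $\prod_iG(x_i-y_i)$ by at most a constant, depending on $m$, times
\[
\sum_{i<i'}\sum_zS(x_i-z)S(y_i-z)S(x_{i'}-z)S(y_{i'}-z)\prod_{l\neq i,i'}S(x_l-y_l).
\]
For fixed $L$ and $f\in C_c(\R^d)$,
\[
\sum_x|f(x/N)|\,S(x-z)=O\big(N^2(1+|z|/N)^{2-d}\big).
\]
After summation against the test functions and normalisation, the error is therefore of order $N^{-2(d+2)}N^{8+d}=N^{4-d}$. By part c, the moments converge to those of the Gaussian fields in the statement. These moments determine the law.
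\end{proof}

\begin{Remark}
It remains to prove Propositions \ref{influence}--\ref{crucial}. The first two are direct consequences of {\rm (A)}. The third takes the place of the Griffiths inequality.
\end{Remark}

\begin{proof}[Proof of Proposition \ref{influence}]
First let $k$ and $k'$ live in a finite set $\Lambda$. Telescope the weight of each walk as in (\ref{tele}), take absolute values, and bound the sum over the final piece by (A). With $\alpha$ acting as a diagonal matrix, this gives
\begin{equation}\label{TV}
\Theta(x,y)\lesssim\sup_j\,(F_{k'+j}\,\alpha\,C)(x,y).
\end{equation}
By (\ref{self}),
\begin{equation}\label{alpha}
\alpha\leq q+\lambda,\qquad\lambda(x)\leq2(J\Theta)(x,x).
\end{equation}
Since $F_{k'+j}\leq2C$, we get $\lambda\lesssim(sS)*\alpha$. Now (\ref{iter}) gives the first bound in (\ref{infl}). The second follows from (\ref{TV}) and the joining rule. Only fields living in $\Lambda$ have been used.

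For an arbitrary field $k$, apply (\ref{infl}) to $k^\Lambda$ and $k^{\Lambda'}$, where $\Lambda\subset\Lambda'$. Here $q\leq1_{\Lambda^c}$, and $S$ is square summable. So $a_{k^\Lambda}(x)$ converges, and the weights of the walks from $x$ to $y$ converge in $\ell^1$, uniformly in $k$ and $\beta$. By (\ref{ibp}) and induction on the degree, all moments converge in the same way. The spins are bounded, so the states converge.

The identities and the bound $F_k\leq2C$ pass to the limit. The proofs of (\ref{TV}), (\ref{alpha}) and (\ref{infl}) then apply to all fields.
\end{proof}

Write $\Delta_za_k=a_{k+1_z}-a_k$, and similarly for $\ell_k$. A special case of (\ref{infl}) is
\begin{equation}\label{single}
|\Delta_za_k(x)|+|\Delta_z\ell_k(x)|\lesssim n^{-1}S(x-z)^2 .
\end{equation}

\begin{proof}[Proof of Proposition \ref{lace}]
\emph{The expansion.} For walks $\eta$ and $\omega$, define
\[
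\Gamma_k(\eta,\omega)=\beta J(\eta^+-\omega_0)\,\bw_{k+\eta}(\omega)\,[a_{k+\eta+\omega^\circ}-a_{k+\omega^\circ}](\omega^+).
\]
Identity (\ref{tele}) with $k'=k+\eta$ gives
\[
F_{k+\eta}(y,\eta^+)=F_k(y,\eta^+)+\sum_\omega\Gamma_k(\eta,\omega)\,F_{k+\omega}(y,\omega^+).
\]
Also $G_k(x,y)=a_k(x)F_{k+1_x}(y,x)$ and $a_k=b_k/(1+b_k\ell_k)$. Iterating from the walk $\eta^0=(x)$ leads to the identity in (\ref{laceeq}), with
\begin{equation}\label{P}
P_k(x,y)=\frac{\delta(x-y)+\sum_{N\geq1}\Pi_k^N(x,y)}{1+b_k(x)\ell_k(x)},\qquad
\Pi^N_k(x,y)=\sum\ \prod_{i=1}^N\Gamma_k(\eta^{i-1},\eta^i).
\end{equation}
The last sum is over walks $\eta^1,\dots,\eta^N$ such that $\eta^N$ ends at $y$. We now bound it with absolute values inside. Since $F_k\lesssim1$ for all fields, the bound also shows that the remainder in the iteration tends to zero.

\medskip\noindent\emph{The diagrams.} Let $x_i$ be the endpoint of $\eta^i$, so that $x_0=x$ and $x_N=y$. In $\Gamma_k(\eta^i,\eta^{i+1})$, add the visits of $\eta^i$ to the field one at a time. The difference in square brackets becomes a sum, over a marked visit of $\eta^i$ to some site $z_i$, of a term $\Delta_{z_i}a_{k+j}(x_{i+1})$. By (\ref{single}), this term is $\lesssim n^{-1}S(z_i-x_{i+1})^2$.

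For $1\leq i<N$, cut $\eta^i$ at its marked visit by (\ref{cut}). Sum over all the pieces from the last to the first, using (A) for each. The walk $\eta^N$ gives $s(x_{N-1}-x_N)$. For $1\leq i<N$, the walk $\eta^i$ gives $s(x_{i-1}-z_i)S(z_i-x_i)$. Then sum over $z_1,\dots,z_{N-1}$ by the joining rule. Since $z_0=x_0$, we obtain the bound
\begin{equation}\label{diagram}
\Big(\frac Kn\Big)^N\sum_{x_1,\dots,x_{N-1}}S(x_1-x_0)^2\prod_{i=1}^{N-1}\big[s(x_{i+1}-x_{i-1})S(x_{i+1}-x_i)\big]\,s(x_N-x_{N-1}).
\end{equation}

The lines in (\ref{diagram}) form three strands from $x_0$ to $x_N$. The first consists of $S$-lines and visits every vertex. The second visits the even vertices and consists of $\lceil N/2\rceil$ $s$-lines. The third visits the odd vertices and consists of one $S$-line followed by $\lfloor N/2\rfloor$ $s$-lines. Every interior vertex lies on exactly two strands. Joining the lines along the strands by (\ref{join}), we find
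\begin{equation}\label{Pibound}
|\Pi^1_k|\lesssim n^{-1}sS^2,\qquad|\Pi_k^N|\leq(K/n)^Ng^{(N-2)/2}s^2S\quad(N\geq2).
\end{equation}
As $\ell_k\lesssim g$, this proves (\ref{laceeq}). The symmetries of $P_0$ are clear from (\ref{P}).

\medskip\noindent\emph{The function $\psi$.} Put $\psi=(\beta P_0-\theta\delta)*C$, so that the identity in (\ref{deconv}) holds. Let $\varepsilon=g^2/n$. Since $3(d-2)\geq d+4$, (\ref{Pibound}) gives $|P_0(u)|\lesssim\varepsilon g[u]^{-d-4}$ for $u\neq0$.

Choose $\kappa=O(\varepsilon)$ so that $\pi(u)=\beta P_0(u)1(u\neq0)-\kappa J(u)$ satisfies $\sum_u\|u\|^2\pi(u)=0$. Then
\[
\psi(x)=-\kappa\delta(x)+\sum_u\pi(u)\big(C(x-u)-C(x)\big),\qquad|\pi(u)|\lesssim\varepsilon g[u]^{-d-4}.
\]
Thus $|\psi|\lesssim\varepsilon S$, which is enough for $|x|\leq20L$.

Let $|x|>20L$. By symmetry, $\pi$ annihilates every polynomial of degree at most two without constant term. We may therefore subtract from $C(x-u)-C(x)$ its discrete Taylor polynomial of degree two in $u$. For $|u|\leq|x|/2$, Lemma \ref{rw} bounds the remainder by $Kg[u]^3[x]^{-d-1}$. These terms contribute $O(\varepsilon g[x]^{-d-1})$. The other terms contribute at most a constant times
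\[
\sum_{|u|>|x|/2}\varepsilon g[u]^{-d-4}\Big(S(x-u)+\frac{[u]^2}{[x]^2}s(x)\Big)\lesssim\varepsilon g[x]^{-d-2}.\qedhere
\]
\end{proof}

We turn to Proposition \ref{crucial}, for which we need some more notation. Fix a field $h$ living in a finite set $\Lambda$. From now on $\alpha,\lambda,\Theta,q$ refer to the pair $k=0$, $k'=h$. We write $b=b_h$, so that $q=1-b$.

\begin{itemize}
\item Given the free walk $X$, mark each time $t\geq0$ independently with probability $q(X_t)$. Let $T$ be the first marked time. It is finite, because $q=1$ outside $\Lambda$.
\item Let $D=\sum_{t\geq0}(bJ)^t$. Thus $D(x,y)=\sum_t\p_x[X_t=y,\,T\geq t]\leq C(x,y)$.
\item Let $H=DqC$. Thus $H(x,y)=\e_x[C(X_T,y)]$ is the weight of the free walks from $x$ to $y$ that are killed.
\item Let $\Phi(x)=(HJ)(x,x)\asymp\e_x[s(X_T-x)]$. This is the weight of the loops at $x$ that are destroyed. In matrix products, $\Phi$ is diagonal.
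\item A \emph{potential} is a function of the form $C\mu$ with $\mu\geq0$. For a matrix $M$, let
\[
\|M\|_*=\sup_{x,y}\frac{(|M|C)(x,y)}{C(x,y)},
\]
where $|M|$ is the entrywise absolute value. This norm is submultiplicative, and $|M|\phi\leq\|M\|_*\phi$ for every potential $\phi$.
\end{itemize}

Decomposition at the first marked time gives $H=C-Db$. So $H$ is symmetric, it is a potential in each variable, and $JH\leq H\leq C$. Using also $C(y,x)C(x,z)\leq C(0)C(y,z)$, we get
\begin{equation}\label{Hfacts}
gq\lesssim\Phi\lesssim g,\qquad\big(q(x)+\Phi(x)\big)S(x-y)\lesssim H(x,x)S(x-y)\lesssim H(x,y).
\end{equation}
Since $H(x,\cdot)$ is a mixture of translates of $C\asymp S$, the joining rule remains valid when one of the four lines is $H$, in the form
\begin{equation}\label{joinH}
(H,S)\mapsto H,\qquad(H,s)\mapsto HJ\leq H .
\end{equation}

The next lemma compares the gain $\Phi$, accumulated along the killed walk, with the loss $H$. This is where the time windows enter.

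\begin{Lemma}\label{window}
For all $x$ and $y$,
\[
(D\Phi C)(x,y)\lesssim gH(x,y)+C(x,y)\Phi(y).
\]
\end{Lemma}

\begin{proof}
The left side is $\sum_vD(x,v)\Phi(v)C(v,y)$. The term $v=y$ is $O(C(x,y)\Phi(y))$.

Let $v\neq y$, so that $C(v,y)\lesssim s(v-y)$. If $|X_T-v|\geq|v-y|$, then $s(X_T-v)\lesssim C(X_T,y)$. Decomposing the complementary event dyadically gives
\begin{equation}\label{split}
\Phi(v)\lesssim H(v,y)+g\sum_rr^{2-d}\,\p_v[|X_T-v|\leq rL],
\end{equation}
where $r\in\{1,2,4,\dots\}$ and $r\leq2[v-y]$.

Consider the first term. For every $z$,
\[
S(x-v)S(v-z)\lesssim S(x-z)\big(S(x-v)+S(v-z)\big).
\]
By (\ref{conv}), $\sum_vC(x,v)s(v-y)C(v,z)\lesssim gC(x,z)$. Since $H(\cdot,y)$ is a potential, it follows that
\[
\sum_vD(x,v)\,s(v-y)H(v,y)\lesssim gH(x,y).
\]

Now fix $r\leq2[v-y]$. Let $B=\{u:|u-v|\leq rL\}$ and $t_r=K_1r^2$. Let $T_B\geq T$ be the first marked time at which the walk is in $B$, and let $T_B'$ be the last such time. For $u\in B$, let $\mu(u)$ be the probability that, for the walk started at $u$, time $0$ is the only such time. By transience and (\ref{early}),
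\begin{align*}
\p_v[X_T\in B]&\leq\p_v[T_B<\infty]=\sum_{u\in B}C(v,u)\mu(u)\\
&\lesssim\sum_{t\leq t_r}\p_v[T_B'=t]\leq\p_v[T_B\leq t_r].
\end{align*}
For $u\in B$ we have $s(v-y)\lesssim C(u,y)$. Also, $C(X_t,y)$ is a nonnegative supermartingale. Hence
\[
s(v-y)\,\p_v[X_T\in B]\lesssim\e_v[C(X_{T_B},y);\,T_B\leq t_r]\leq\e_v[C(X_T,y);\,T\leq t_r].
\]
By the Markov property and a change in the order of summation,
\begin{align*}
\sum_vD(x,v)\,\e_v[C(X_T,y);\,T\leq t_r]&=\sum_{t\geq0}\e_x[C(X_T,y);\,t\leq T\leq t+t_r]\\
&\leq(t_r+1)H(x,y).
\end{align*}
So the second term of (\ref{split}) contributes at most $Kg\sum_rr^{4-d}H(x,y)\lesssim gH(x,y)$.
\end{proof}

We use this lemma to compare $P_h$ with $P_0$. Define
\[
Q=\sup\big\{\|F_k(I-b_kJ)\|_*:\ k\text{ lives in }\Lambda\big\}.
\]

\begin{Lemma}\label{compare}
Assume {\rm (A)} and $Q\leq4$. Then
\[
|P_h-P_0|(x,y)\lesssim E(x,y):=\Phi(x)\delta(x-y)+H(x,y)\,(sS)(x-y).
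\]
\end{Lemma}

\begin{proof}
\emph{First differences.} Let $k=h+j$. Then $b_k\leq b$, and $F_k=F_k(I-b_kJ)\sum_t(b_kJ)^t$. So, for $f\geq0$ and any potential $\phi$,
\begin{equation}\label{dom}
Df\leq\phi\quad\text{implies}\quad F_{h+j}f\leq4\phi .
\end{equation}

Let $\kappa=\sup_x\lambda(x)/\Phi(x)$. This is finite, because $\lambda$ is bounded, $\Phi>0$, and $\Phi\gtrsim g$ outside $\Lambda$. By (\ref{alpha}) and Lemma \ref{window},
\[
(D\alpha C)(x,y)\lesssim H(x,y)+\kappa\big(gH(x,y)+C(x,y)\Phi(y)\big).
\]
The right side is a potential in $x$. By (\ref{TV}) and (\ref{dom}), it also bounds $\Theta(x,y)$ up to a constant.

Apply $J$ and set $x=y$. Since $(JH)(x,x)=\Phi(x)$ and $(JC)(0)\lesssim g$, (\ref{alpha}) gives $\lambda\lesssim(1+\kappa g)\Phi$. Thus $\kappa\lesssim1+\kappa g$, and so $\kappa\lesssim1$. Together with (\ref{Hfacts}), this proves
\begin{equation}\label{first}
\lambda\lesssim\Phi,\qquad\alpha\lesssim q+\Phi,\qquad\Theta\lesssim H .
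\end{equation}

\medskip\noindent\emph{Second differences.} Let $W(x,z)=\sup_j|\Delta_za_{h+j}(x)-\Delta_za_j(x)|$, which is at most $2$. By (\ref{self}) and (\ref{tele}), for every field $k$,
\begin{align*}
\Delta_za_k(x)&=-a_k(x)\,a_{k+1_z}(x)\big(\tfrac2n\delta(x-z)+\Delta_z\ell_k(x)\big),\\
\Delta_z\ell_k(x)&=\sum_\omega\beta J(x-\omega_0)\,\bw_{k+1_x+1_z}(\omega)\,\Delta_za_{k+1_x+\omega^\circ}(\omega^+)\,F_{k+1_x+\omega}(x,\omega^+).
\end{align*}
Change $k$ from $j$ to $h+j$ in one factor at a time. By (\ref{single}) and (\ref{first}),
\begin{align*}
W(x,z)\lesssim{}&\alpha(x)S(x-z)^2+\sum_uH(x,u)S(x-u)S(u-z)^2\\
&+\sum_u(sS)(x-u)W(u,z).
\end{align*}
The first two terms are $O(H(x,z)S(x-z))$, by (\ref{Hfacts}) and (\ref{joinH}). Then (\ref{iter}) and one more use of (\ref{joinH}) give
\begin{equation}\label{second}
W(x,z)\lesssim H(x,z)S(x-z).
\end{equation}

\medskip\noindent\emph{The diagrams.} In deriving (\ref{diagram}) we wrote $\Pi_k^N$ as a sum, over marked walks, of products of fewer than $3N$ factors that depend on $k$. Each of them is either the weight $\bw_{k+j}$ of a piece or a term $\Delta_za_{k+j}$. Change $k$ from $0$ to $h$ in one factor at a time, and sum over the pieces as before. By (\ref{first}) and (\ref{second}), each change is bounded by the same diagram with one line replaced by $H$, and without the factors $1/n$.

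Join the lines along the strands, using (\ref{join}) and (\ref{joinH}). The strand that contains $H$ becomes $H(x,y)$. If $N\geq2$, one of the other strands has at least $\lfloor N/2\rfloor$ $s$-lines. Therefore
\[
|\Pi_h^N-\Pi_0^N|(x,y)\leq K^Ng^{(\lfloor N/2\rfloor-1)/2}H(x,y)(sS)(x-y),\qquad N\geq2,
\]
and the sum over $N$ is $O(E(x,y))$. For $N=1$ we keep the initial step $J$, and obtain
\[
|\Pi^1_h-\Pi^1_0|(x,y)\lesssim(JH)(x,y)S(x-y)^2+H(x,y)(sS)(x-y)\lesssim E(x,y).
\]
Finally, the denominator in (\ref{P}) changes by $|b\ell_h-\ell_0|\leq\lambda+q\ell_0\lesssim\Phi$. By (\ref{Pibound}) and (\ref{Hfacts}), this also contributes $O(E)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{crucial}]
Fix $\Lambda$. For fields living in $\Lambda$, the matrices $G_k$ vanish outside $\Lambda\times\Lambda$ and are Lipschitz in the inverse temperature, uniformly in $k$. So $Q$ is finite and continuous on $[0,\beta]$. At $0$ we have $F_k=I$ and $Q\leq2$. We will show that $Q\leq4$ implies $Q\leq3$, together with the two bounds in the proposition. By continuity, this is enough.

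Assume $Q\leq4$, and let $h$ live in $\Lambda$. Recall from (\ref{thetachi}) that $0\leq\theta<1$. Put
\[
D_\theta=\sum_{t\geq0}(\theta bJ)^t\leq D,\qquad M=F_h(I-\theta bJ).
\]
Then $F_h=MD_\theta$. The rows of $M$ have finite support, and $\|M\|_*<\infty$. The resolvent identity gives $D_\theta(1-\theta b)JC=C-D_\theta\leq C$. Since $(1-\theta)b\leq1-\theta b$, it follows that
\begin{equation}\label{two}
\begin{aligned}
\|D_\theta(I-J)\|_*&=\|I-D_\theta(1-\theta b)J\|_*\leq2,\\
\|D_\theta(I-bJ)\|_*&=\|I-(1-\theta)D_\theta bJ\|_*\leq2 .
\end{aligned}
\end{equation}

The transpose of (\ref{laceeq}) is $G_h=F_hP_h^{\mathsf T}b$. Hence $F_h=I+\beta F_hP_h^{\mathsf T}bJ$. By (\ref{deconv}), this can be written as
\begin{equation}\label{Meq}
M=I+M\Big(D_\theta(I-J)\psi+\beta D_\theta(P_h^{\mathsf T}-P_0)\Big)bJ .
\end{equation}
We have $\|bJ\|_*\leq1$. By (\ref{two}) and (\ref{deconv}), the first term in the bracket has norm $O(g^2)$.

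For the second term, note that $E$ and $P_0$ are symmetric, so Lemma \ref{compare} gives $|P_h^{\mathsf T}-P_0|\lesssim E$. Joining $H$ with $s$ as in (\ref{joinH}),
\[
\sum_uH(x,u)s(x-u)S(x-u)C(u,y)\lesssim(HJ)(x,x)\,S(x-y)\lesssim\Phi(x)C(x,y).
\]
Thus $EC\lesssim\Phi C$. By Lemma \ref{window} and (\ref{Hfacts}),
\[
D_\theta\,|P_h^{\mathsf T}-P_0|\,C\lesssim D\Phi C\lesssim gC .
\]
So the second term has norm $O(g)$. Now (\ref{Meq}) gives $\|M\|_*\leq1+O(g)\|M\|_*$, that is,
\[
\|M\|_*\leq1+O(g).
\]

By (\ref{two}), $\|F_h(I-bJ)\|_*\leq2\|M\|_*\leq3$. As $h$ was arbitrary, $Q\leq3$. Next,
\[
F_h\leq|M|\,C\leq(1+O(g))\,C .
\]
Finally, letting $y\to\infty$ in the definition of $\|M\|_*$ shows that the row sums of $|M|$ are at most $\|M\|_*$. Therefore
\[
\sum_yF_h(x,y)\leq\frac{\|M\|_*}{1-\theta}=\|M\|_*(1+\beta\chi)\lesssim\chi .\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{Aiz} M. Aizenman. Geometric analysis of $\varphi^4$ fields and Ising models. Parts I and II. \emph{Comm. Math. Phys.} 86 (1982).

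\bibitem{BBS} R. Bauerschmidt, D. Brydges and G. Slade. Scaling limits and critical behaviour of the 4-dimensional $n$-component $|\varphi|^4$ spin model. \emph{J. Stat. Phys.} 157 (2014).

\bibitem{BM} R. Berezin and L. Mytnik. Asymptotic behaviour of the critical value for the contact process with rapid stirring. \emph{J. Theoret. Probab.} 27 (2014).

\bibitem{BHK} E. Bolthausen, R. van der Hofstad and G. Kozma. Lace expansion for dummies. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 54 (2018). arXiv:1512.01481.

\bibitem{BFS} D. Brydges, J. Fr\"ohlich and T. Spencer. The random walk representation of classical spin systems and correlation inequalities. \emph{Comm. Math. Phys.} 83 (1982).

\bibitem{BHH} D. Brydges, T. Helmuth and M. Holmes. The continuous-time lace expansion. \emph{Comm. Pure Appl. Math.} 74 (2021). arXiv:1905.09605.

\bibitem{BS} D. Brydges and T. Spencer. Self-avoiding walk in 5 or more dimensions. \emph{Comm. Math. Phys.} 97 (1985).

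\bibitem{DMPS} H. Duminil-Copin, A. Markar, R. Panis and G. Slade. A random walk approach to high-dimensional critical phenomena. arXiv:2605.21438 (2026).

\bibitem{Fro} J. Fr\"ohlich. On the triviality of $\lambda\varphi^4_d$ theories and the approach to the critical point in $d\geq4$ dimensions. \emph{Nuclear Phys. B} 200 (1982).

\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50 (1976).

\bibitem{Gin} J. Ginibre. General formulation of Griffiths' inequalities. \emph{Comm. Math. Phys.} 16 (1970).

\bibitem{HHS} T. Hara, R. van der Hofstad and G. Slade. Critical two-point functions and the lace expansion for spread-out high-dimensional percolation and related models. \emph{Ann. Probab.} 31 (2003).

\bibitem{HS} R. van der Hofstad and A. Sakai. Critical points for spread-out self-avoiding walk, percolation and the contact process above the upper critical dimensions. \emph{Probab. Theory Related Fields} 132 (2005).

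\bibitem{Kup} A. Kupiainen. On the $1/n$ expansion. \emph{Comm. Math. Phys.} 73 (1980).

\bibitem{LL} G. Lawler and V. Limic. \emph{Random Walk: A Modern Introduction.} Cambridge University Press, 2010.

\bibitem{LT} B. Lees and L. Taggi. Exponential decay of transverse correlations for $O(N)$ spin systems and related models. \emph{Probab. Theory Related Fields} 180 (2021).

\bibitem{Sak1} A. Sakai. Lace expansion for the Ising model. \emph{Comm. Math. Phys.} 272 (2007).

\bibitem{Sak2} A. Sakai. Correct bounds on the Ising lace-expansion coefficients. \emph{Comm. Math. Phys.} 392 (2022). arXiv:2003.09856.

\bibitem{ST} G. Slade and A. Tomberg. Critical correlation functions for the 4-dimensional weakly self-avoiding walk and $n$-component $|\varphi|^4$ model. \emph{Comm. Math. Phys.} 342 (2016).

\end{thebibliography}
\end{document}
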